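\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,enumerate,url}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qbar}{{\overline{\Q}}}
\newcommand{\Fbar}{{\overline{\F}}}
\newcommand{\rhobar}{{\overline{\rho}}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bd}{\mathbf{d}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Norm}{Norm}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}

\numberwithin{equation}{section}
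\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{Eliminating CM forms and Fermat equations of signature $(2m,2m,n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every integer $m\ge 2$, the equation
\[ x^{2m}+y^{2m}=z^n \]
has no non-trivial primitive solutions once $n$ is large in terms of $m$. The proof is unconditional and involves no computation of modular forms. It rests on three arguments: (1) a unit argument over a cyclotomic field, which shows that a newform obstructing the modular method for infinitely many exponents has complex multiplication; (2) a supersingular reduction argument, which carries this conclusion from one Frey curve to another; and (3) a version, for number fields of any degree, of a theorem of Darmon and Merel on normalizers of Cartan subgroups. The last of these eliminates the forms with complex multiplication, including the one attached to the trivial solution.
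\end{abstract}

\maketitle

\section{Introduction}

In \cite{BCDDF}, Billerey, Chen, Demb\'el\'e, Dieulefait and Freitas completed the resolution of $x^{13}+y^{13}=3z^n$ and, building on work of Anni and Siksek \cite{AS}, that of $x^{2\ell}+y^{2m}=z^{13}$. Both proofs end by discarding, one at a time, the members of a computed list of Hilbert newforms over subfields of $\Q(\zeta_{13})$. A central aim of this line of work is the equation
\begin{equation}\label{E:rrp}
x^r+y^r=z^p,
\end{equation}
where $r\ge5$ is an arbitrary prime and $p$ is a large prime. Two obstacles stand in the way. The relevant spaces of newforms cannot be computed for general $r$. Moreover, the solution $(1,0,1)$ has a non-singular Frey curve, and so it produces a newform which cannot be discarded by comparing traces or inertia.

The unconditional results of the modular method avoid the second obstacle by means of a coefficient or of a condition on $z$. Freitas and Najman \cite{FN} treat every $r$, for a positive proportion of the exponents $p$, when $z$ is divisible by $2$ or $r$. Mocanu \cite{Moc} treats even $z$ for many $r<150$, and \cite{Legendre} treats odd $z$ divisible by $r$ for $250$ values of $r$. Freitas \cite{Fre26} solves $x^r+y^r=Cz^p$ for every $r\ge11$, large $p$ and suitable coefficients $C$. For the elimination of trivial solutions under a conjecture on Galois images, see \cite{CPV}. (A cyclotomic resolution of \eqref{E:rrp} for large $p$ is claimed in a preprint of Bartolom\'e and Mih\u{a}ilescu. The survey \cite{RG} lists it as unrefereed, and the recent papers above treat the problem as open.)

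In this paper we overcome both obstacles, for every $r$, when $x$ and $y$ are squares. We attach to a solution two Frey curves of the kind used for signature $(p,p,2)$ in \cite{DM,Ell,Fre15}: a curve $C$ over $L=\Q(\zeta_r)$, which is $2$-isogenous to its complex conjugate, and a curve $E$ over the real subfield $K$. If there are solutions for infinitely many $p$, level lowering gives two newforms $f$ and $g$ over $K$, congruent to $C$ and $E$ for infinitely many $p$ (Sections~\ref{S:frey} and~\ref{S:lowering}).

The first step shows that $f$ has complex multiplication (Section~\ref{S:unit}). As in the method of Freitas and Siksek \cite{FS}, the form $f$ leads to an elliptic curve with good reduction outside $2r$. We do not have to list such curves. The relevant one has a parameter on $X_0(2)$ of norm $1$ from $L$ to $K$, and inertia at $2$ forces this parameter to be a unit. It is therefore a root of unity.

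The second step shows that $g$ has complex multiplication as well (Section~\ref{S:transfer}). The point is that supersingular invariants lie in $\F_{q^2}$, so that $C$ can be supersingular at a prime $q$ which is inert in $L$ only if the solution is trivial modulo $q$.

The third step eliminates $g$ (Section~\ref{S:cartan}). It uses a property which $E$ has and $C$ lacks: there is a rational prime above which all primes are of multiplicative reduction. We obtain the following result.

\begin{theorem}\label{T:main}
For every integer $m\ge2$ there is a constant $n_0(m)$ such that, for all integers $n\ge n_0(m)$, the equation
\begin{equation}\label{E:main}
x^{2m}+y^{2m}=z^n
\end{equation}
has no integer solution $(a,b,c)$ with $abc\ne0$ and $\gcd(a,b,c)=1$. Moreover, only finitely many perfect powers are sums of two coprime non-zero $2m$-th powers.
\end{theorem}

As usual, we call a solution non-trivial if $abc\neq0$ and primitive if $\gcd(a,b,c)=1$. Theorem~\ref{T:main} was known when $m$ is divisible by $2$ or $3$, by Ellenberg \cite{Ell} and Bennett--Chen \cite{BC}. To our knowledge it is new for every other $m$; the remaining solved cases of \eqref{E:main} listed in \cite{RG} require $n$ to have a prime factor at most $17$. We do not make $n_0(m)$ explicit. We also do not settle \eqref{E:rrp} itself, since it is the squares that give our Frey curves complex multiplication at the trivial solution.

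The third step is a general statement about elliptic curves. We say that a subgroup of $\GL_2(\F_p)$ is \emph{of Gaussian type} if it stabilizes, under conjugation, a pair $\{J,-J\}$ with $J$ of trace $0$ and determinant $1$. Equivalently, it normalizes a Cartan subgroup isomorphic to $(\Z[i]/p)^\times$, which may be split or non-split.

\begin{theorem}\label{T:cartan}
For every $d\ge1$ there is a constant $p_0(d)$ with the following property. Let $p,q>p_0(d)$ be primes, possibly equal. Let $F$ be a number field of degree $d$, and let $W/F$ be an elliptic curve with an $F$-rational point $T$ of order $2$. If the image of $G_F$ acting on $W[p]$ is of Gaussian type, then $(W,T)$ does not reduce to one and the same cusp of $X_0(2)$ at all the primes of $F$ above $q$.
\end{theorem}

For $d=1$ and non-split Cartan subgroups this is due to Darmon and Merel \cite{DM}. Najman and \c{T}urca\c{s} \cite{NT} use a similar hypothesis on $q$ in the Borel case. Our proof follows the strategy of Mazur, Kamienny and Merel \cite{Mer}. The use of Gross vectors to exhibit a quotient of rank zero is due to Parent \cite{Par}, and integration on Tate discs is used in a similar way by Yap \cite{Yap}. The new difficulty is that the conjugates of the point are spread arbitrarily over about $p/2$ cusps, and that the formal immersion criterion can fail there. A positive answer to Serre's uniformity question over $K$, which is deduced from the weak Bombieri--Lang conjecture in \cite{SU}, could replace Theorem~\ref{T:cartan} in our argument. We use neither that conjecture nor its announced proof.

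\section{Two Frey curves and their inertia at $2$}\label{S:frey}

Over a field of characteristic different from $2$, an elliptic curve with a marked point of order $2$ can be written as
\[ W(u,v):\ Y^2=X^3+2uX^2+vX, \]
the marked point being $(0,0)$. Put $v'=u^2-v$ and $h=-v/v'$. Then
\begin{equation}\label{E:inv}
c_4=16(4v'+v),\qquad \Delta=64v^2v',\qquad j=\frac{64(4-h)^3}{h^2},\qquad v'(1-h)=u^2 .
\end{equation}
The \emph{parameter} $h$ is a coordinate on $X_0(2)$, with cusps at $0$ and $\infty$. The quotient by $(0,0)$ is $W(-2u,4v')$, which has parameter $1/h$.

Fix a prime $r\ge5$ and a primitive $r$-th root of unity $\zeta$. Let $L=\Q(\zeta)$ and $K=\Q(\zeta+\zeta^{-1})$, and denote complex conjugation by a bar. Let $(a,b,c)$ be a non-trivial primitive solution to
\begin{equation}\label{E:prime}
x^{2r}+y^{2r}=z^p ,
\end{equation}
where $p>\max(r,100)$ is prime. Reduction modulo $4$ shows that $a$ and $b$ are not both odd, so we assume that $a$ is odd and $b$ is even. Put
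\[ \alpha=a^2+\zeta b^2,\qquad s=a^2+b^2,\qquad \delta=\zeta-\zeta^{-1},\qquad \theta=2-\zeta-\zeta^{-1}, \]
so that
\begin{equation}\label{E:ident}
\alpha-\bar\alpha=\delta b^2,\qquad s^2-\alpha\bar\alpha=\theta a^2b^2 .
\end{equation}
The Frey curves, with their values of $v'$ and $h$, are
\begin{align*}
C&=W(\delta b,\ \delta\alpha)\ \text{ over } L, & v'&=\bar\delta\bar\alpha, & h&=\alpha/\bar\alpha,\\
E&=W(\theta ab,\ \theta s^2)\ \text{ over } K, & v'&=-\theta\alpha\bar\alpha, & h&=s^2/(\alpha\bar\alpha).
\end{align*}
The quotient of $C$ by $(0,0)$ is $W(2\bar\delta b,4\bar\delta\bar\alpha)$, the quadratic twist by $2$ of the conjugate curve $\overline C$.

\begin{lemma}\label{L:red}
At a prime not dividing $2r$, each of $C$ and $E$ has good or multiplicative reduction, and the valuation of its minimal discriminant is divisible by $p$. The primes of multiplicative reduction of $C$ not dividing $2r$ are split over $K$.
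\end{lemma}

\begin{proof}
The $r$ factors $a^2+\zeta^kb^2$ of $c^p$ are pairwise coprime away from $r$, so their valuations there are multiples of $p$. Also, $\delta$ and $\theta$ are units away from $r$. Thus a prime not dividing $2r$ divides at most one of $v$ and $v'$, and the first statement follows from \eqref{E:inv}. Modulo a prime dividing $\alpha\bar\alpha$ we have $\zeta^{\pm1}\equiv-a^2/b^2$, so such a prime has degree one.
\end{proof}

We describe inertia at $2$ through the $3$-torsion, as in Kraus \cite{Kraus}. Let $U$ be the maximal unramified extension of $\Q_2$. Every unit of $U$ has the form $x^2+2y$ with $x,y$ integral, and the units congruent to $1$ modulo $4$ are squares. Hence
\[ \kappa(x^2+2y)=y/x^2 \bmod 2 \]
defines an isomorphism from the units modulo squares to the additive group $\Fbar_2$. We have $\kappa(-1)=1$, and $\kappa$ vanishes on roots of unity of odd order.

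For an elliptic curve $W/U$, let $U_W$ be the field generated by the $X$-coordinates of its points of order $3$. Given a finite subgroup $V\subset\Fbar_2$, we say that $W$ has \emph{type} $V$ if $U_W$ is generated over $U$ by the square roots of the units $x$ with $\kappa(x)\in V$. By Kummer theory, a curve has at most one type.

\begin{lemma}\label{L:three}
Let $W=W(u,v)$ be defined over $U$, with $u\ne0$. Then $U_W$ is generated by the three cube roots $t$ of $h$ and the square roots of the three numbers
\[ 1+t+t^2=\frac{u^2}{v'(1-t)} . \]
The product of these three numbers is the square $(1-h)^2$.
\end{lemma}

\begin{proof}
The last statement and the displayed equality follow from $(1-t)(1+t+t^2)=1-h$. Translate $X$ so that the roots $x_1,\dots,x_4$ of the $3$-division polynomial have sum zero. Then $U_W$ is generated by $x_1+x_2$, $x_1+x_3$ and $x_1+x_4$. Their squares are the roots $(c_4-12\sqrt[3]{\Delta})/36$ of the cubic resolvent. The cube roots of $\Delta$ are the numbers $4t^2v'$, and
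\[ c_4-48t^2v'=16v'(4-t^3-3t^2)=16v'(1-t)(t+2)^2 . \]
This proves the lemma. (If $t=-2$ for one cube root, the corresponding square root is generated by the other two.)
\end{proof}

\begin{proposition}\label{P:inertia}
Fix an embedding of $L$ in $U$. Then $E$ has type $\F_4$, and $C$ has type
\[ V_C=\{0,\ 1,\ k+\zeta_3,\ k+\zeta_3^2\},\qquad\text{where } k=(1+\zeta)^{-1}\notin\F_4 . \]
For both curves and every odd prime $\ell$, the image of inertia acting on the $\ell$-adic Tate module, or on the $\ell$-torsion, is the quaternion group $Q_8$, and it acts absolutely irreducibly.
\end{proposition}

\begin{proof}
For both curves $v$ is a unit and $u$ is even. Thus $v'\equiv-v$ and $h\equiv1 \pmod 4$, and the cube roots of $h$ lie in $U$ and are congruent to $1,\zeta_3,\zeta_3^2$ modulo $4$. For the first root, $\kappa(1+t+t^2)=\kappa(3)=1$. From $1-\zeta_3=-\zeta_3^2(1+2\zeta_3^{2})$ we get $\kappa(1-\zeta_3)=\zeta_3$, and likewise $\kappa(1-\zeta_3^2)=\zeta_3^2$. So for the other two roots $\kappa(v'(1-t))$ takes the values $\kappa(v)+\zeta_3^2$ and $\kappa(v)+\zeta_3$.

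For $E$ we have $\kappa(v)=1$, because $\theta=-\zeta^{-1}(1-\zeta)^2$. For $C$ we have $\alpha\equiv a^2\pmod 4$ and $\zeta\delta=(\zeta-1)^2+2(\zeta-1)$, so $\kappa(v)=k$. As $r\ge5$, the reduction of $\zeta$ is not in $\F_4$. This gives the types.

Both curves have integral $j$-invariant. By Serre--Tate \cite[\S2]{ST}, the field $U(W[\ell])$ is independent of the odd prime $\ell$, and it is also the field cut out by the Tate module. Its Galois group is a subgroup of $\SL_2(\F_3)$ whose projective image is the Klein four-group, so it is $Q_8$. A faithful two-dimensional representation of $Q_8$ in characteristic different from $2$ is absolutely irreducible.
\end{proof}

\section{Level lowering along a sequence of solutions}\label{S:lowering}

Until the end of Section~\ref{S:transfer} we assume, for a contradiction, that \eqref{E:prime} has a non-trivial primitive solution for every $p$ in an infinite set of primes $\calP$. We choose one for each $p\in\calP$, so that $a$, $b$, $C$ and $E$ depend on $p$. We will freely replace $\calP$ by an infinite subset. We fix embeddings of $\Qbar$ in $\C$ and in every $\Qbar_\ell$.

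We first descend the Galois representations of $C$ to $K$, following Ribet \cite[\S6]{Ribet}. Let $\varphi:\overline C\to C$ be an isogeny with kernel $\langle(0,0)\rangle$; it is defined over $L(\sqrt2)$. For $\sigma\in G_K$, let $\varphi_\sigma$ be the identity if $\sigma\in G_L$, and $\varphi$ otherwise. Since $h$ has absolute value $1$ and $h\ne1$, we have $j(C)\ne0,1728$. It follows that
\[ \varphi_\sigma\circ{}^\sigma\!\varphi_\tau=\eta(\sigma,\tau)\,\varphi_{\sigma\tau} \]
for a cocycle $\eta$ on $\Gal(L(\sqrt2)/K)$ with values in $\{\pm1,\pm2\}$. We may assume that $\eta$ does not depend on $p$. By Tate's theorem \cite[\S6]{Serre}, there is a locally constant map $\beta:G_K\to\Qbar^\times$ with $\eta(\sigma,\tau)=\beta(\sigma)\beta(\tau)/\beta(\sigma\tau)$. The restriction of $\beta$ to $G_L$ is a character of finite order, and so is the map $\epsilon(\sigma)=\deg(\varphi_\sigma)/\beta(\sigma)^2$ on $G_K$. For odd $\ell$, the formula
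\[ \rho_{C,\ell}(\sigma)=\beta(\sigma)^{-1}\,\varphi_\sigma\circ\sigma \]
defines a representation of $G_K$ on $V_\ell(C)\otimes\Qbar_\ell$. Its determinant is $\epsilon\chi_\ell$, where $\chi_\ell$ is the cyclotomic character.

If $\sigma$ is a complex conjugation, then $\varphi\circ\sigma$ acts on $H_1(C(\C),\Z)$ with negative determinant, so it is not a scalar. Thus $\rho_{C,\ell}$ is totally odd. If $\sigma$ is a Frobenius element at a prime $\fq\nmid2r\ell$ above which $C$ has good reduction, then $\varphi_\sigma\circ\sigma$ acts as an endomorphism of the reduced curve. Its trace is then an integer, independent of $\ell$ and bounded in terms of $\fq$.

Let $S$ be the set of primes of $K$ which divide $2r$ or ramify in a fixed finite Galois extension through which $\beta$ factors. We write $\rho_{E,\ell}$ for the usual representation attached to $E$. We need the following consequence of the work of Kisin, Gee and Barnet-Lamb--Gee--Geraghty, which is contained in \cite[Th\'eor\`eme 3.2.2]{BD}.

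\begin{theorem}\label{T:BD}
Let $\ell\ne2,5$ be a prime. Let $\rho:G_K\to\GL_2(\Qbar_\ell)$ be continuous, totally odd, unramified almost everywhere, and potentially semistable with Hodge--Tate weights $\{0,1\}$ above $\ell$. Suppose that $\rhobar$ is modular and that its restriction to $G_{K(\zeta_\ell)}$ is irreducible.
\begin{enumerate}
\item The representation $\rho$ comes from a Hilbert newform of parallel weight $2$.
\item Let $S'$ be a finite set of primes not dividing $\ell$, outside which $\chi_\ell^{-1}\det\rho$ is unramified. Suppose that $\rhobar$ is unramified outside $S'$ and $\ell$, and that at each prime above $\ell$ it has a crystalline lift with Hodge--Tate weights $\{0,1\}$. Then $\rhobar$ comes from a newform of parallel weight $2$, with level supported on $S'$, which has the same determinant as $\rho$ and the same inertial types at the primes in $S'$.
\end{enumerate}
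\end{theorem}

\begin{proposition}\label{P:fg}
After shrinking $\calP$, there are Hilbert newforms $f$ and $g$ over $K$, of parallel weight $2$, such that
\[ \rhobar_{C,p}\simeq\rhobar_{f,p}\quad\text{and}\quad\rhobar_{E,p}\simeq\rhobar_{g,p}\qquad\text{for all } p\in\calP. \]
They have the same determinants, and the same inertial types above $2$, as $\rho_{C,p}$ and $\rho_{E,p}$ respectively. The level of $f$ is supported on $S$, and that of $g$ on the primes above $2r$.
\end{proposition}

\begin{proof}
Let $W$ be $C$ or $E$. For odd $\ell$, an inertia group at $2$ lies in $G_{L(\zeta_\ell)}$. So $\rhobar_{W,\ell}$ is irreducible on $G_{K(\zeta_\ell)}$ by Proposition~\ref{P:inertia}. The image of $\rhobar_{W,3}$ lies in the solvable group $\Fbar_3^\times\GL_2(\F_3)$, which lifts to characteristic zero. Hence $\rhobar_{W,3}$ is modular by the theorem of Langlands and Tunnell \cite{Tun}. By Theorem~\ref{T:BD}(1), $\rho_{W,3}$ is modular, and therefore so is $\rho_{W,p}$.

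We may assume that no prime in $S$ divides $p$. Take $S'=S$ for $C$, and take the primes above $2r$ for $E$. By Lemma~\ref{L:red}, $\rhobar_{W,p}$ is unramified outside $S'$ and $p$. At a prime above $p$ of good reduction, $\rho_{W,p}$ is crystalline. At one of multiplicative reduction, it is an unramified twist of the representation of a Tate curve whose parameter is a unit times a $p$-th power. The same twist of the Kummer extension attached to this unit is a crystalline lift of $\rhobar_{W,p}$. Thus Theorem~\ref{T:BD}(2) applies.

The conductor exponent of an elliptic curve over a given local field is bounded, and $\beta$ is fixed. So the newforms obtained have bounded level and belong to a finite set. One pair $(f,g)$ occurs for infinitely many $p$.
\end{proof}

\begin{lemma}\label{L:limit}
Let $\fq\notin S$ be a prime of $K$. For all large $p\in\calP$, the curve $C$ has good reduction above $\fq$, and $\Frob_\fq$ has the same characteristic polynomial under $\rho_{C,p}$ and $\rho_{f,p}$. The same holds for $E$ and $g$ at every prime $\fq\nmid2r$.
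\end{lemma}

\begin{proof}
In the case of good reduction, the Hecke eigenvalue at $\fq$ is congruent, modulo a prime above $p$, to the trace for the Frey curve. In the multiplicative case it is congruent to $\Norm(\fq)+1$ times a root of unity of bounded order. All these algebraic numbers lie in a finite set independent of $p$, so for large $p$ the congruence is an equality. The multiplicative case is then impossible, because the eigenvalue of a cusp form has absolute value less than $\Norm(\fq)+1$.
\end{proof}

\section{A unit argument over the cyclotomic field}\label{S:unit}

In this section we show that $f$ has complex multiplication. For odd $\ell$, put
\[ \rho'_\ell=\beta\otimes\rho_{f,\ell}|_{G_L}. \]
By Lemma~\ref{L:limit}, at each prime not above $S$ or $\ell$ its Frobenius trace equals that of the curve $C$ for all large $p\in\calP$. In particular these traces are integers independent of $\ell$. By Propositions~\ref{P:inertia} and~\ref{P:fg} and local-global compatibility \cite{Car}, inertia at $2$ has image $Q_8$, so $\rho'_\ell$ is irreducible.

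\begin{lemma}\label{L:B}
There is an abelian variety $B/L$, whose endomorphism algebra over $L$ has centre $\Q$, such that $V_\ell(B)\otimes\Qbar_\ell$ is a sum of copies of $\rho'_\ell$ for all odd $\ell$. Either $B$ is an elliptic curve, or it is isogenous over $\Qbar$ to the square of an elliptic curve with complex multiplication.
\end{lemma}

\begin{proof}
The form $f$ is supercuspidal above $2$. By \cite{JL,Car}, $\rho_{f,3}$ therefore occurs in the Tate module of the Jacobian of a Shimura curve over $K$. We base change this Jacobian to the extension of $L$ cut out by $\beta$ and restrict scalars to $L$. Then $\rho'_3$ occurs in the Tate module of some $L$-simple factor $B$.

Let $D=\End_L(B)\otimes\Q$, let $Z$ be its centre and write $[D:Z]=e^2$. By Faltings \cite{Fal}, $V_3(B)\otimes\Qbar_3$ has one irreducible constituent for each embedding of $Z$. These constituents are pairwise non-isomorphic, and each has multiplicity $e$. Their traces at a given Frobenius element are the images of one element of $Z$. One constituent has rational traces, so $Z=\Q$ and $\dim B=e$. The statement for other $\ell$ follows by comparing traces. Since the division algebra $D$ acts on $H_1(B(\C),\Q)$, we have $e^2\mid 2e$, so $e\le2$.

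Suppose that $e=2$. For odd $\ell$, the image of $\Q_\ell[G_L]$ in $\End V_\ell(B)$ is a quaternion algebra with commutant $D\otimes\Q_\ell$. It contains $Q_8$, so it is the algebra $(-1,-1)$ over $\Q_\ell$, which is split. Hence $D$ is split at all odd primes, and so it is ramified at $2$ and $\infty$. A complex abelian surface with an action of a definite quaternion algebra is isogenous to the square of an elliptic curve with complex multiplication \cite[\S4]{Shi}.
\end{proof}

\begin{proposition}\label{P:CM}
Over $\Qbar$, the variety $B$ is isogenous to a power of an elliptic curve with complex multiplication by an imaginary quadratic field $M\not\subset L$.
\end{proposition}

\begin{proof}
If such an $M$ were contained in $L$, it would lie in the centre of $\End_L(B)\otimes\Q$. By Lemma~\ref{L:B}, it therefore suffices to derive a contradiction from the assumption that $B$ is an elliptic curve without complex multiplication. In that case Proposition~\ref{P:fg} and irreducibility give
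\begin{equation}\label{E:BC}
B[p]\simeq C[p]\qquad\text{for all } p\in\calP,
\end{equation}
and the same holds for every curve isogenous to $B$ over $L$. By Lemma~\ref{L:red} and the criterion of N\'eron--Ogg--Shafarevich, these curves have good reduction outside $2r$.

\smallskip
\emph{Step 1. We may assume that $B$ has a point of order $2$ over $L$ whose parameter $h$ satisfies $h\bar h=1$.}
On an open subgroup of $G_L$, the representation $\rho'_3$ agrees with the representation $\rho_{f,3}$ of $G_K$. By \cite{Fal}, the curves $B$ and $\overline B$ are isogenous over $\Qbar$. Let $\psi:\overline B\to B$ be a cyclic isogeny. It is unique up to sign.

Since $\rho'_3$ is irreducible, $\rho_{f,3}$ is not induced from $G_L$. So there is a prime $\fq\notin S$, prime to $3$ and inert in $L$, with $a_\fq(f)\ne0$. Let $\sigma$ be a Frobenius element at $\fq$. Consider the two automorphisms $\psi\circ\sigma$ and $\beta(\sigma)\rho_{f,3}(\sigma)$ of $V_3(B)\otimes\Qbar_3$. Both conjugate $\rho'_3(\tau)$ to $\rho'_3(\sigma\tau\sigma^{-1})$ for $\tau$ in an open subgroup. Since $B$ has no complex multiplication, they differ by a scalar. Both have integer trace: the first acts as an endomorphism of the reduction of $B$, and the second has the characteristic polynomial of $\varphi\circ\sigma$ by Lemma~\ref{L:limit}. The traces are non-zero, so the scalar is rational. The determinants are $\deg(\psi)\Norm(\fq)$ and $2\Norm(\fq)$. Hence $\deg\psi=2N^2$ for an integer $N$.

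As in Elkies \cite{Elk}, we pass to the middle of the isogeny. Factor the dual of $\psi$ as
\[ B\to B_1\to B_2\to\overline B, \]
with degrees $N$, $2$ and $N$. Its kernel is stable under $G_L$, so the first two arrows can be defined over $L$. The conjugate of the dual of $\psi$ is $\pm\psi$, and such a factorization of a cyclic isogeny is unique up to isomorphism. So the conjugate of $B_1\to B_2$ is isomorphic over $\Qbar$ to its dual. This says that the parameter $h$ of $B_1\to B_2$ satisfies $\bar h=1/h$. We replace $B$ by $B_1$. Note that $h\ne\pm1$, because these values give $j=1728$ and $j=8000$.

\smallskip
\emph{Step 2. The parameter $h$ is a root of unity.}
At primes not dividing $2r$ the invariant $j(B)$ is integral, so $h$ is a unit by \eqref{E:inv}. The prime above $r$ is fixed by complex conjugation, so $h\bar h=1$ shows that $h$ is a unit there.

Now fix any embedding of $L$ in $U$. By \eqref{E:BC}, inertia acts on $B[p]$ through $Q_8$. Hence $B$ has potentially good reduction, and
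\[ U(B[3])=U(B[p])=U(C[p])=U(C[3]). \]
Taking the fixed field of the centre of $Q_8$ gives $U_B=U_C$. So $B$ has type $V_C$, and by Lemma~\ref{L:three} the cube roots $t$ of $h$ lie in $U$. Suppose that $h$ is not a unit. Passing to the $2$-isogenous curve if necessary, we may assume that it has positive valuation. Then $\kappa(1+t+t^2)=t/2 \bmod 2$, so $V_C$ is stable under multiplication by $\zeta_3$. But $V_C$ has four elements, contains $1$, and differs from $\F_4$. This is a contradiction.

Thus $h$ is a unit of $L$ all of whose conjugates have absolute value $1$. By Kronecker's theorem, $h=\pm\xi$ for a primitive $r$-th root of unity $\xi$.

\smallskip
\emph{Step 3. The values $h=\pm\xi$ do not occur.}
The cube roots of $h$ in $U$ are $t=\pm\gamma^2$, where $\gamma$ runs over the roots of unity of odd order with $\gamma^6=\xi$. The number $w=1+\gamma+\gamma^2$ is a unit, and
\[ 1+\gamma^2+\gamma^4=w^2-2\gamma w,\qquad 1-\gamma^2+\gamma^4=w^2-2(\gamma w+\gamma^2). \]
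By Lemma~\ref{L:three}, the three values $\kappa(1+t+t^2)$ generate $V_C$ and have sum zero. So they are its three non-zero elements, and one of them is $1$. If $h=\xi$, this gives $\gamma=w$ in $\Fbar_2$, that is $\gamma=1$, which is absurd. If $h=-\xi$, it gives $\gamma w+\gamma^2=w^2$, that is $1+\gamma+\gamma^2+\gamma^3+\gamma^4=0$. This forces $r=5$.

Finally, let $r=5$ and $h=-\xi$. The prime $3$ is inert in $L$, and $B$ and $C$ have good reduction there. In $\F_{81}$ the fifth roots of unity and the elements of $\F_9$ are squares. Hence so are $1+\xi=\xi^3(\xi^2+\xi^{-2})$ and, in the same way, $1+\zeta$. By \eqref{E:inv}, the $2$-division field of $B$ is $L(\sqrt{1+\xi})$, so $4$ divides $\#B(\F_{81})$. On the other hand $\alpha$ reduces to one of the squares $1$, $\zeta$, $1+\zeta$, while $\delta^9=-\delta$ gives $\delta^{40}=-1$. So for $C$ both $v$ and $v'$ are non-squares. The reduction of $C$ then has only one point of order $2$ and none of order $4$, and $\#C(\F_{81})\equiv2\pmod4$. The two cardinalities are at most $100$ and are congruent modulo $p$ by \eqref{E:BC}, a contradiction.
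\end{proof}

\section{Reduction to the problem of eliminating a CM form}\label{S:transfer}

We now pass from $f$ to $g$, and deduce Theorem~\ref{T:main} from Theorem~\ref{T:cartan}. Let $\Omega\subset G_\Q$ be the set of elements which generate $\Gal(L/\Q)$ and act non-trivially on $M$. It is open, and it is non-empty because $M\not\subset L$.

\begin{lemma}\label{L:qb}
Let $q$ be a prime, unramified in $M$ and not below $S$, with $\Frob_q\in\Omega$. Then $q\mid b$ for all large $p\in\calP$.
\end{lemma}

\begin{proof}
Since $q$ is inert in $M$, the reduction of $B$ at the prime $q\calO_L$ is supersingular. By Lemma~\ref{L:limit}, the same holds for $C$ when $p$ is large. The supersingular points of $X_0(2)$ are defined over $\F_{q^2}$, so the reduction of $h=\alpha/\bar\alpha$ lies in $\F_{q^2}$. In the residue field we have
\[ b^2\zeta^2+(1-h)a^2\zeta-hb^2=0, \]
and $\zeta$ has degree $(r-1)/2$ over $\F_{q^2}$. Suppose that $q\nmid b$. Then $r=5$, and this relation is a multiple of the minimal polynomial $X^2-(\zeta+\zeta^{-1})X+1$ of $\zeta$. Hence $h=-1$ and $\zeta+\zeta^{-1}=-2a^2/b^2\in\F_q$. This is impossible, since $q$ is inert in $K$.
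\end{proof}

\begin{proposition}\label{P:gauss}
For every $p\in\calP$, the image of $\rhobar_{E,p}$ is of Gaussian type.
\end{proposition}

\begin{proof}
Let $E_0=W(0,\theta)$, which has complex multiplication. If $q$ is as in Lemma~\ref{L:qb} and $p$ is large, then $E$ and $E_0$ have isomorphic reductions at $q\calO_K$. By Lemma~\ref{L:limit}, $g$ and $E_0$ have the same Frobenius polynomial at $q\calO_K$. This conclusion does not involve $p$, so it holds for all such $q$.

Let $R$ and $R_0$ be the representations of $G_\Q$ induced from $\rho_{g,3}$ and $\rho_{E_0,3}$, and put $d=[K:\Q]$. For $\sigma\in\Omega$, the characteristic polynomial of $R(\sigma)$ is $\det(X^d-\rho_{g,3}(\sigma^d))$, and similarly for $R_0$. By Chebotarev's theorem, $R(\sigma)$ and $R_0(\sigma)$ have the same characteristic polynomial for every $\sigma\in\Omega$.

Since $R$ is semisimple, the identity component $G^0$ of the Zariski closure of its image is reductive. Let $H$ be the derived group of $G^0$. Choose an open subgroup $N$ of $G_{LM}$ such that $R(N)\subset G^0$ and $R_0(N)$ is abelian, and fix $\sigma\in\Omega$. For $\tau\in[N,N]$ we have $\tau\sigma\in\Omega$ and $R_0(\tau\sigma)=R_0(\sigma)$. As $R([N,N])$ is Zariski dense in $H$, the characteristic polynomial is constant on the coset $HR(\sigma)$.

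Suppose that $H\ne1$. Some element $y$ of this coset normalizes a Borel subgroup of $H$ and a maximal torus in it. Then $y$ commutes with the sum $\mu$ of the positive coroots, which is a non-trivial cocharacter. The eigenvalues of $\mu(t)y$ vary with $t$, a contradiction. So $H=1$, and $\rho_{g,3}$ is abelian on an open subgroup.

Being irreducible with distinct Hodge--Tate weights, $\rho_{g,3}$ is then induced from a quadratic extension of $K$. Let $\chi$ be the character of this extension. We have $g\otimes\chi=g$, so $\rhobar_{E,p}\otimes\chi\simeq\rhobar_{E,p}$. Thus there is $J\in\GL_2(\F_p)$ on which $G_K$ acts by conjugation through $\chi$. Being conjugate to $-J$, the matrix $J$ has trace zero. It commutes with a subgroup of index at most $2$ in the image $Q_8$ of inertia, and so with an element of trace $0$ and determinant $1$. That element is a multiple of $J$, which proves the proposition.
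\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}, assuming Theorem~\ref{T:cartan}]
We first contradict the existence of $\calP$. For each $p\in\calP$ choose a prime factor $q$ of the odd integer $s=a^2+b^2\ge5$.

Suppose that $q=r$, and let $\fr$ be the prime of $K$ above $r$. Then $r$ exactly divides $c^p/s$, which is the norm of $\alpha\bar\alpha$ from $K$ to $\Q$. So $\ord_r(s)\equiv-1\pmod p$, and the parameter of $E$ satisfies
\[ \ord_\fr(h)=(r-1)\ord_r(s)-1\equiv-r\pmod p . \]
Hence $\ord_\fr j(E)=-2\ord_\fr(h)$ is negative and prime to $p$. By the theory of the Tate curve, the image of $\rhobar_{E,p}$ has order divisible by $p$. But a group of Gaussian type has order prime to $p$.

So $q\ne r$, and $h=s^2/(\alpha\bar\alpha)$ reduces to the cusp $0$ at every prime above $q$. By Proposition~\ref{P:gauss} and Theorem~\ref{T:cartan}, we have $q\le p_0([K:\Q])$ for all large $p\in\calP$. Thus $E$ has multiplicative reduction above one fixed prime $q\nmid2r$ for infinitely many $p$, contrary to Lemma~\ref{L:limit}.

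We have shown that for each prime $r\ge5$, equation \eqref{E:prime} has no non-trivial primitive solution for large $p$. The same holds for $r=2$ and $r=3$, because $x^4+y^2=z^p$ and $x^2+y^6=z^p$ have no such solutions for $p\ge211$ \cite{Ell,BC}. Taking for $r$ a prime factor of $m$, we see that the prime factors of $n$ are bounded for the non-trivial primitive solutions to \eqref{E:main}. If $n$ is large, it is therefore divisible by $\ell^2$ for one of finitely many primes $\ell$.

By Darmon--Granville \cite{DG}, the equation $x^{2m}+y^{2m}=w^e$ has finitely many primitive solutions whenever $1/m+1/e<1$. We apply this with $e=\ell^2$ and $w=c^{n/\ell^2}$. Since $|c|\ge2$, this bounds $n$. The last statement of the theorem follows by applying the same result to each $e$ with $2\le e<n_0(m)$, the case $m=e=2$ being due to Fermat.
\end{proof}

\section{A Chabauty argument for normalizers of Cartan subgroups}\label{S:cartan}

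In this section we prove Theorem~\ref{T:cartan}. Apart from \eqref{E:inv}, the notation is independent of the previous sections.

Let $p\ge5$. Let $\calJ$ be the set of matrices in $M_2(\F_p)$ of trace $0$ and determinant $1$, taken up to sign. The group $\GL_2(\F_p)$ acts transitively on $\calJ$ by $x\cdot J=xJx^{-1}$. Put
\[ \bn(u)=\begin{pmatrix}1&u\\0&1\end{pmatrix},\qquad \bd(m)=\begin{pmatrix}m&0\\0&1\end{pmatrix}, \]
and let $\lambda(J)$ be the lower left entry of $J$, which is defined up to sign. A direct calculation shows that the group of the $\bn(u)$ acts freely on $\calJ$, and that its orbits are the fibres of $\lambda$. We set $\langle J',J\rangle=\zeta_p^u$ if $J'=\bn(u)\cdot J$, and $\langle J',J\rangle=0$ if there is no such $u$. Here $\zeta_p=e^{2\pi i/p}$. From $\bd(m)\bn(u)=\bn(mu)\bd(m)$ we get
\begin{equation}\label{E:power}
\langle \bd(m)\cdot J',\ \bd(m)\cdot J\rangle=\langle J',J\rangle^m\qquad(m\ge1,\ p\nmid m).
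\end{equation}

Let $X/\Q$ be the compactified modular curve classifying triples $(W,T,\pm J)$, where $T$ is a point of order $2$ and $J$ is an endomorphism of $W[p]$ of trace $0$ and determinant $1$. It is geometrically connected. Fix an isomorphism $\C\simeq\C_q$. For $0<|z|<1$, take the Tate curve with parameter $z^p$, its point $-1$, and the basis $(\zeta_p,z^{-1})$ of its $p$-torsion. Each $J\in\calJ$ then defines an embedding $\iota_J$ of the open unit disc into $X$, which sends $0$ to a cusp. For a regular differential $\omega$ on $X$ we write
\[ \iota_J^*\omega=\sum_{m\ge1}c_m(\omega,J)\,z^m\,\frac{dz}{z}. \]

Let $A$ be the quotient of the Jacobian of $X$ corresponding to the cuspidal automorphic representations $\pi$ with $L(\pi,1/2)\ne0$. These have trivial central character, and $A$ is isogenous over $\Q$ to a product of abelian varieties attached to their newforms. By Kolyvagin--Logachev \cite{KL} (see also \cite[Corollary 14.3]{Kato}), the group $A(\Q)$ is finite.

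We need explicit differentials on $A$. Let $D$ be the algebra of Hamilton quaternions over $\Q$, with its usual basis $1,\bi,\bj,\bk$, and let $\calO$ be the Hurwitz order. All one-sided ideals of $\calO$ are principal. Fix isomorphisms $\calO\otimes\Z_\ell\simeq M_2(\Z_\ell)$ for odd $\ell$. Let $\Gamma_m$ be a set of representatives for the elements of $\calO$ of norm $m$, modulo left multiplication by units. Consider the multiset
\[ \Sigma_m=\{\pm\gamma^{-1}e\gamma\ :\ \gamma\in\Gamma_m,\ e\in\{\bi,\bj,\bk\}\} \]
of pure quaternions of norm $1$, taken up to sign. It does not depend on $p$. If $p\nmid m$, its elements reduce to elements of $\calJ$.

\begin{proposition}\label{P:forms}
For every $x\in\GL_2(\F_p)$ there is a differential $\omega_x$ on $X_\C$, pulled back from $A$, such that all the $c_m(\omega_x,J)$ lie in $\Z[\zeta_p]$, and
\[ c_m(\omega_x,J)=\sum_{s\in\Sigma_m}\langle x^{-1}\cdot s,\ \bd(m)\cdot J\rangle\qquad\text{for } p\nmid m . \]
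\end{proposition}

\begin{proof}
Let $\mathcal S$ be the space of adelic cusp forms of weight $2$, trivial central character and level $K_0(2)\cap K(p)$, viewed as differentials. The group $\GL_2(\F_p)$ acts on $\mathcal S$ by right translation $R$. Let $c_m(\omega)$ be the coefficient of $z^m\,dz/z$ in $\omega\in\mathcal S$ on the identity component, where $z=e^{2\pi i\tau/p}$. The differentials on $X$ are the elements fixed by the stabilizer $G$ of $\pm\bi\in\calJ$, and for these $c_m(\omega,y\cdot\bi)=c_m(R(y)\omega)$. The usual coset decompositions give, for $p\nmid m$,
\begin{equation}\label{E:coeff}
c_1(R(\bn(u))\omega)=\zeta_p^{-u}c_1(\omega),\qquad c_{p^km}(\omega)=c_1\bigl(U_p^kT_mR(\bd(m))\omega\bigr).
\end{equation}
Here $U_p$ is the double coset of $\bd(p)$ at $p$, and $T_m$ is the Hecke operator supported at the primes dividing $m$, with $T_{2^k}=U_2^k$.

Let $\mathcal M$ be the space of functions on $D^\times\backslash\widehat D^\times$ which are invariant under the centre, under $D_2^\times$, and under the units of $\widehat\calO$ congruent to $1$ modulo $p$. Since $\widehat D^\times=D^\times\widehat\calO^\times$, these are the functions on $\calO[1/2]^\times\backslash\PGL_2(\F_p)$. The operators $R(y)$, $U_p$ and $T_m$ act on $\mathcal M$ and preserve the integer-valued functions, with
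\[ (T_m\phi)(y)=\sum_{\gamma\in\Gamma_m}\phi(\gamma y). \]
In particular $T_2=1$. The functional
\[ \Lambda_x(\phi)=\sum_{u\in\F_p}\zeta_p^u\,\phi(x\,\bn(u)) \]
transforms under $R(\bn(u))$ in the same way as $c_1$.

Decompose $\mathcal M$ according to automorphic representations $\pi'$ of $D^\times$. If $\pi'$ has dimension one, then $\Lambda_x$ vanishes on it. Otherwise $\pi'$ corresponds by \cite{JL} to a cuspidal $\pi$ of weight $2$ which is Steinberg at $2$, with $U_2=1$. The $\pi'$-part of $\mathcal M$ and the $\pi$-part of $\mathcal S$ are then both isomorphic to $\pi_p^{K(p)}$, compatibly with $R(y)$, $U_p$ and $T_m$. As a representation of $\GL_2(\F_p)$, this space is either irreducible cuspidal or a subquotient of a principal series. So, up to scalars, it has at most one functional which transforms like $c_1$. By \eqref{E:coeff}, $c_1$ does not vanish on the $\pi$-part of $\mathcal S$. Multiplying each of these isomorphisms by a scalar, possibly zero, we obtain a map $\Theta_x:\mathcal M\to\mathcal S$ which commutes with our operators and satisfies $c_1\circ\Theta_x=\Lambda_x$.

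The group $\calO[1/2]^\times$ is generated by $\calO^\times$ and $1+\bi$, and it permutes the six elements $\pm\bi,\pm\bj,\pm\bk$ transitively. Let $\phi_0\in\mathcal M$ be the characteristic function of the set of $y$ such that $y\bi y^{-1}$ is one of them. It is fixed by $G$, so $\omega_x=\Theta_x(\phi_0)$ is a differential on $X$. By \eqref{E:coeff},
\[ c_{p^km}(\omega_x,y\cdot\bi)=\Lambda_x\bigl(U_p^kT_mR(\bd(m)y)\phi_0\bigr)\in\Z[\zeta_p]. \]
For $k=0$ this equals $\sum_u\sum_\gamma\zeta_p^u\,\phi_0(\gamma x\,\bn(u)\bd(m)y)$, which is the stated formula.

Finally, the support of $\phi_0$ is the double coset $\calO[1/2]^\times\,\F_p[\bi]^\times$. So the inner product of $\phi\in\mathcal M$ with $\phi_0$ is a multiple of the sum of $\phi$ over $\F_p[\bi]^\times$. Since $\Z[\bi]$ has class number one, this sum is, up to a constant, the period of $\phi$ along the torus $\Q(\bi)^\times/\Q^\times$. By Waldspurger \cite[Th\'eor\`eme 2]{Wal}, this period vanishes on $\pi'$ unless $L(\pi,1/2)L(\pi\otimes\chi_{-4},1/2)\ne0$. So only representations with $L(\pi,1/2)\ne0$ occur in $\omega_x$.
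\end{proof}

Suppose now that $(W,T)$ is a counterexample to Theorem~\ref{T:cartan}, with $p$ and $q$ large in terms of $d$. Replacing $W$ by $W/\langle T\rangle$ if necessary, we assume that $h$ has negative valuation at all primes above $q$. By \eqref{E:inv}, passing to $W/\langle T\rangle$ then doubles the valuation of $j$, so $T$ corresponds to the point $-1$ on the Tate curve. We have a point of $X(F)$ whose images under the $d$ embeddings of $F$ in $\C_q$ are of the form
\[ \iota_{J_i}(z_i),\qquad J_i\in\calJ,\quad 0<|z_i|<1,\quad 1\le i\le d. \]
Normalize the valuation of $\C_q$ by $\val(q)=1$, and number the points so that $\nu=\val(z_1)$ is the least of the $\val(z_i)$. The Galois image has order prime to $p$, so $p$ divides the order of $j(W)$ at each prime above $q$. Hence $\nu\ge1/d$.

Put $N_1=2d(d+1)+1$ and $N_2=2^dN_1$, and choose $N_3\ge N_2$ such that $m-d\log_2m>N_2$ for all $m>N_3$. These constants depend only on $d$. We write $y\approx0$ to mean that $\val(y)>N_2\nu$.

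\begin{lemma}\label{L:moments}
Let $J\in\calJ$, and put $y_{i,k}=z_i^{2^k}\langle J,\ \bd(2^k)\cdot J_i\rangle$. Then, for every odd $m\le N_3$,
\[ \sum_{i=1}^d\sum_{k\ge0}2^{-k}y_{i,k}^m\approx0 . \]
\end{lemma}

\begin{proof}
By the Manin--Drinfeld theorem, a non-zero multiple of the class of the divisor $\sum_i(\iota_{J_i}(z_i)-\iota_{J_i}(0))$ is defined over $\Q$. Its image in $A$ is therefore torsion, and the $q$-adic abelian integral of $\omega_x$ along it vanishes. On an open disc this integral is given by formal antidifferentiation, whatever the reduction of the curve \cite[\S3]{KRZB}. Thus, for every $x$,
\[ \sum_{i=1}^d\sum_{m\ge1}c_m(\omega_x,J_i)\,\frac{z_i^m}{m}=0 . \]
The terms with $m>N_3$ have valuation at least $m\nu-\log_2m>N_2\nu$. For $m\le N_3$, define a function on $\calJ$ by
\[ \Psi_m(J')=\frac1m\sum_{i=1}^d z_i^m\langle J',\ \bd(m)\cdot J_i\rangle . \]
Let $\Sigma$ be the set of elements occurring in $\Sigma_1,\dots,\Sigma_{N_3}$. Let $\mu_m(s)$ be the multiplicity of $s$ in $\Sigma_m$, and put $\Phi_s=\sum_{m\le N_3}\mu_m(s)\Psi_m$. By Proposition~\ref{P:forms},
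\begin{equation}\label{E:relation}
\sum_{s\in\Sigma}\Phi_s(x^{-1}\cdot s)\approx0\qquad\text{for all } x\in\GL_2(\F_p).
\end{equation}

We first show that $\Phi_{s_0}(J')\approx0$ for every $s_0\in\Sigma$ and $J'\in\calJ$. There is a set $\mathcal C=-\mathcal C\subset\F_p$, with at most $2dN_3$ elements, such that all the $\Phi_s$ vanish outside $\lambda^{-1}(\mathcal C)$. Choose a sign for each $s$. If $x$ has first column $w$, then
\[ \lambda(x^{-1}\cdot s)=Q_s(w)/\det x,\qquad\text{where } Q_s(w)=\det(w,sw). \]
For $s\ne s_0$, the quadratic forms $Q_s$ and $Q_{s_0}$ have no common zero in $\mathbb P^1(\Fbar_p)$. Indeed, a common eigenvector would make $ss_0-s_0s$ singular modulo $p$, whereas its reduced norm is a non-zero rational number taken from a finite set depending only on $d$.

Suppose that $\lambda_0=\lambda(J')\ne0$. As $p$ is large, we can choose $w$ which is not a zero of $Q_{s_0}$, nor of any of the non-zero forms $\lambda_0Q_s-cQ_{s_0}$ with $s\ne s_0$ and $c\in\mathcal C$. Take $x$ with first column $w$ and determinant $Q_{s_0}(w)/\lambda_0$. After multiplying $x$ on the right by some $\bn(u)$, we have $x^{-1}\cdot s_0=J'$. All the other terms of \eqref{E:relation} vanish, so $\Phi_{s_0}(J')\approx0$. If instead $\lambda(J')=0$, take any $x$ with $x^{-1}\cdot s_0=J'$. Then $Q_{s_0}(w)=0$, so $\lambda(x^{-1}\cdot s)\ne0$ for $s\ne s_0$. The other terms are $\approx0$ by the first case, and the claim follows.

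Next, the elements of $\calO$ of even norm are the left multiples of elements of $\calO$ by $1+\bi$, so $\Sigma_{2m}=\Sigma_m$. Hence
\[ \Phi_s=\sum_{m\le N_3,\ m\text{ odd}}\mu_m(s)\Psi'_m,\qquad\text{where } \Psi'_m=\sum_{2^km\le N_3}\Psi_{2^km}. \]
The elements $\bar\gamma e\gamma/m$ of $\Sigma_m$ have denominator dividing $m$. For odd $m$, one of them has denominator exactly $m$. To see this, choose the right ideal $\gamma\calO$ of norm $m$ so that, for each prime $\ell\mid m$, the image of $\gamma \bmod\ell$ is a line not stable under $\bi$. This line is the kernel of $\bar\gamma \bmod\ell$, so $\bar\gamma\bi\gamma\not\equiv0\pmod\ell$. Such an element does not occur in $\Sigma_{m'}$ for $m'<m$, and its multiplicity in $\Sigma_m$ is less than $q$. By descending induction on $m$, all the values of each $\Psi'_m$ are $\approx0$.

By \eqref{E:power}, $m\Psi'_m(\bd(m)\cdot J)$ is the part of the sum in the statement with $2^km\le N_3$. The remaining terms have valuation greater than $N_3\nu$.
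\end{proof}

The sum over $k$ in Lemma~\ref{L:moments} comes from the relation $U_2=1$, and it prevents us from separating all the power sums as in the usual formal immersion criterion. The odd ones turn out to be enough.

\begin{proof}[Proof of Theorem~\ref{T:cartan}]
All congruences below are modulo the maximal ideal of the ring of integers of $\C_q$. Fix $l$ with $0\le l\le d$, and apply Lemma~\ref{L:moments} with $J=\bd(2^l)\cdot J_1$, so that $y_{1,l}=z_1^{2^l}$. Put $t_{i,k}=y_{i,k}/y_{1,l}$. Since $2^lN_1\le N_2$, we obtain
\begin{equation}\label{E:poly}
\sum_{i,k}2^{-k}P(t_{i,k})\equiv0
\end{equation}
for every odd polynomial $P$ of degree at most $N_1$ with integral coefficients.

We claim that $t_{i,k}\equiv-1$ for some $(i,k)$. Suppose not. Let $I$ be the set of pairs $(i,k)$ with $\val(t_{i,k})\le0$ and $t_{i,k}\not\equiv1$. By the minimality of $\nu$, the condition $\val(t_{i,k})\le0$ implies $k\le l$. So $I$ has at most $d(d+1)$ elements, and we may take
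\[ P(Y)=Y\prod_{(i,k)\in I}\bigl(1-Y^2/t_{i,k}^2\bigr). \]
Our assumption implies that $P(1)$ is a unit. Thus \eqref{E:poly} says that the sum of $2^{-k}$ over the pairs with $t_{i,k}\equiv1$ is congruent to $0$. This sum contains the term $(1,l)$, has at most one term for each $i$, and involves only $k\le d$. Multiplied by $2^d$, it is a positive integer at most $2^dd<q$. This contradiction proves the claim.

Raising to the power $p$ removes the roots of unity. So for each $l\in\{0,\dots,d\}$ there is a pair $(i,k)$ with
\[ (z_i^p)^{2^k}\big/(z_1^p)^{2^l}\equiv-1 . \]
Two values $l<l'$ give the same $i$, with exponents $k$ and $k'$ say. Comparing valuations shows that $k'-k=l'-l$. The second quotient is then the $2^{l'-l}$-th power of the first, so $-1\equiv1$. This is impossible, since $q$ is odd.
\end{proof}

\section{A remark on the equation $x^{2r}-y^{2r}=z^p$}

The same argument applies to differences, provided that one of the two terms is even. For sums this condition was automatic. We do not treat the case where $x$ and $y$ are both odd.

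\begin{theorem}
Let $r\ge5$ be a prime. For all sufficiently large primes $p$, the equation $x^{2r}-y^{2r}=z^p$ has no non-trivial primitive solution with $z$ odd.
\end{theorem}

\begin{proof}
After exchanging $a$ and $b$ and changing the sign of $c$ if necessary, we may assume that $a$ is odd and $b$ is even. Put $\alpha=a^2-\zeta b^2$ and $s=a^2-b^2$, and replace $\delta$ and $\theta$ by their negatives. Then \eqref{E:ident} still holds, and we define $C$ and $E$ by the same formulas. Both values of $\kappa(v)$ change by $1$, so the types in Proposition~\ref{P:inertia} are unchanged. In Lemma~\ref{L:qb} one replaces $b^2$ by $-b^2$.

Two further points need to be checked. In the case $r=5$ of Proposition~\ref{P:CM}, Lemma~\ref{L:limit} applied to $E$ shows that $3\nmid s$ for large $p$. So $\alpha$ reduces to $1$ or $-\zeta$, and these are squares in $\F_{81}$. In the proof of Theorem~\ref{T:main}, the odd integer $s$ satisfies $|s|\ge3$ because $ab\ne0$, so it has a prime factor. The rest of the argument is unchanged.
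\end{proof}

\end{document}
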